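# The vacuum Einstein equations in CMCSH gauge are well posed below H²

Claude

*Autonomous unpublished manuscript*

**Abstract.** Q. Wang proved local well-posedness of the vacuum Einstein equations in the constant mean curvature, spatially harmonic (CMCSH) gauge for data in $H^s\times H^{s-1}$, $s>2$. We prove existence, uniqueness and continuous dependence for $s>2-\frac1{44}$, with no symmetry or smallness assumption. This is below the regularity of the bounded $L^2$ curvature theorem.

## 1. Introduction

Let $\Sigma$ be a closed connected 3-manifold with a smooth metric $\hat g$. Put $\mathcal H^\sigma=H^\sigma\times H^{\sigma-1}$ and $U^l_{ij}=\Gamma^l_{ij}-\hat\Gamma^l_{ij}$. The CMCSH system for the metric $g$, second fundamental form $k$, lapse $n$ and shift $Y$ is

$$\partial_tg=-2nk+\mathcal L_Yg,\qquad \partial_tk_{ij}=-\nabla_i\nabla_jn+n(R_{ij}+tk_{ij}-2k_{il}k^l_j)+\mathcal L_Yk_{ij},\tag{1.1}$$

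$$R=|k|^2-t^2,\qquad \nabla^ik_{ij}=0,\qquad \operatorname{tr}k=t,\qquad U^l:=g^{ij}U^l_{ij}=0,\tag{1.2}$$

$$-\Delta n+|k|^2n=1,\qquad \mathcal J_gY^l=-2nk^{ij}U^l_{ij}+2k^{il}\partial_in-t\nabla^ln.\tag{1.3}$$

Here $\mathcal J_gY=g^{ij}(\hat\nabla_i\hat\nabla_jY+\hat R(Y,\partial_i)\partial_j)$ is the Jacobi operator of the harmonic map $\mathrm{id}:(\Sigma,g)\to(\Sigma,\hat g)$. Solutions are understood in distributions, with $(n,Y)\in L^\infty_tH^2$.

### Known results

Andersson and Moncrief [AM] proved well-posedness in $\mathcal H^s$ for $s>5/2$, and Wang [W] for $s>2$. In wave coordinates the range $s>2$ is due to Klainerman–Rodnianski [KR] and Smith–Tataru [ST], and it is sharp in that gauge [EL].

The lowest regularity reached so far without symmetry is, to my knowledge, that of the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel [KRS]. It bounds the lifespan of smooth, maximally foliated solutions at the level $s=2$. It was localised in [Cz]; see [CW] for recent work on the maximality assumption. It does not address uniqueness or continuous dependence at that regularity. Its authors state that they expect no well-posedness result for general data with $s<2$ [KRS, §1.2].

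### New results

Let $\mathcal D^s_M$ be the set of data satisfying (1.2) with $t=t_0$, together with

$$\|(g,k)\|_{\mathcal H^s}\le M,\quad g\ge M^{-1}\hat g,\quad M^{-1}\le -t\le M,\quad \|X\|_{L^2}\le M\|\mathcal J_gX\|_{L^2}\ \ \forall X\in H^2.\tag{1.4}$$

**Theorem 1.** Let $s>87/44$ and $M\ge1$. There are $T,C>0$, depending only on $s,M,\hat g$, such that the following hold on $I=[t_0-T,t_0+T]$.

1. Each datum in $\mathcal D^s_M$ has a solution in $C(I;\mathcal H^s)\cap C^1(I;\mathcal H^{s-1})$. It is unique in $C(I;\mathcal H^s)$, and
$$\|(g,k)\|_{L^\infty\mathcal H^s}+\|(\hat\nabla g,k)\|_{L^2C^{-1/4}}\le C.$$
2. If the datum lies in $\mathcal H^r$ with $r>s$, then $\|(g,k)\|_{C(I;\mathcal H^r)}\le C_r\|(g,k)(t_0)\|_{\mathcal H^r}$.
3. The solution map $\mathcal D^s_M\to C(I;\mathcal H^s)$ is continuous. It is Lipschitz for the norms of $\mathcal H^{1/2}$ and $C(I;\mathcal H^{1/2})$.

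The last condition in (1.4) says that (1.3) determines the shift. It holds, after enlarging $M$, whenever $\hat g$ has negative sectional curvature. Some such condition is needed for uniqueness at any regularity: if $\hat g$ has a Killing field, a solution can be composed with a time-dependent isometry. For the lifespan of smooth solutions the condition can be dropped.

**Theorem 2.** Let $87/44<s<2$. Consider smooth vacuum data on $\Sigma$ with constant mean curvature $t_0$, satisfying only the first three bounds in (1.4). Their development contains a smooth CMC foliation for $|t-t_0|\le T(s,M,\hat g)$. In suitable coordinates, $\|(g,k)(t)\|_{\mathcal H^s}\le C(s,M,\hat g)$ on this interval.

The exponent $87/44$ comes from the method, and I do not claim that it is sharp.

### Method

We never bound $\partial g$ in $L^1L^\infty$, and we use no control of null cones. The energy estimates need only $\partial g\in L^2C^{-1/4}$, which Strichartz estimates with loss provide. The gain comes from the fact that high frequencies of $(g,k)$ are almost transverse and traceless (TT). Every contraction of three TT waves vanishes to second order at collinear frequencies, and these are the only resonances.

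The strategy of balanced energy estimates, a multiplier built by induction on scales, and differences in $\mathcal H^{1/2}$ comes from the work of Ai, Ifrim and Tataru on minimal surfaces [AIT]. The inversion of a transverse Laplacian in §5 resembles [RT], and is a version of the Doppler formula for gravitational waves [EW].

We use standard paraproduct and Moser estimates [BCD], the $S_{\rho,\delta}$ calculus, and elliptic theory with $H^s$ coefficients [Ma]. We also use Tataru's theorem, combined here with Bernstein's inequality.

**Theorem A** ([Ta]). Let $\mathbf g$ be uniformly Lorentzian on $J\times\mathbb R^3$, with uniformly spacelike time slices and $|J|\,\|\partial_{t,x}^2\mathbf g\|_{L^1L^\infty}\lesssim1$. Then for $p>2$,
$$\|P_\lambda\partial_{t,x}\phi\|_{L^pL^\infty}\lesssim\lambda^{3/2-1/p}\big(\|\partial_{t,x}\phi\|_{L^\infty L^2}+\|\mathbf g^{\mu\nu}\partial_\mu\partial_\nu\phi\|_{L^1L^2}\big).$$

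**Notation.** $P_\lambda$, for dyadic $\lambda\ge1$, are Littlewood–Paley projections, $f_\lambda=P_\lambda f$, and $C^\sigma=B^\sigma_{\infty,\infty}$. The letter $\epsilon$ denotes a small positive constant, and $\lambda^{0+}$ an arbitrarily small power. We often use $H^a\cdot H^b\subset H^{a+b-3/2}$, valid for $a,b<3/2$ and $a+b>0$.

In §§2–7 we fix $87/44<s<2$. Solutions are **controlled**: they satisfy (1.4) at every time of an interval $I$ with $|I|\le1$. Constants may depend on $M$.

## 2. Reduction to approximate TT waves

### 2.1 Elliptic estimates

Put $V=(\hat\nabla g,k)$, $\ell=\log(\det g/\det\hat g)$ and $\mathfrak e=(n,Y,\ell)$. For $s-\frac32\le\alpha\le\frac34$ put
$$B_\alpha(t)=1+\|V(t)\|_{C^{\alpha-1}},\qquad B=B_{3/4}.$$
Sobolev embedding gives $B_{s-3/2}\lesssim1$. The letter $F$ denotes any smooth function of $(t,x,g,n,Y)$. The symbol $*$ denotes a fixed linear combination of metric contractions.

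When $U=0$,
$$R_{ij}=-\tfrac12g^{ab}\hat\nabla_a\hat\nabla_bg_{ij}+\hat\nabla g*\hat\nabla g+F.$$
The Hamiltonian constraint is therefore an elliptic equation for $\ell$. Together with (1.3), it gives
$$g^{ab}\hat\nabla_a\hat\nabla_b\mathfrak e=F\cdot(V\otimes V,\ V\otimes\partial n,\ \partial n,\ 1).\tag{2.1}$$

**Lemma 2.1.** We have $n\gtrsim1$ and $\|\mathfrak e\|_{H^{12/5}}+\|\partial_t(n,Y)\|_{H^{7/5}}\lesssim1$. For $r\ge s$,
$$\|V\otimes V\|_{H^{r-2+\alpha}}+\|\mathfrak e\|_{H^{r+\alpha}}\lesssim B_\alpha\|(g,k)\|_{\mathcal H^r}.$$

*Proof.* We have $V\otimes V\in H^{2/5}$. The lapse operator is coercive because $|k|^2\ge t^2/3$. It and $\mathcal J_g$ are thus uniformly invertible $H^{\sigma+2}\to H^\sigma$ for $-1\le\sigma\le2/5$. This bounds $n$, then $Y$, and (2.1) bounds $\ell$. The weak Harnack inequality and $\int|k|^2n=\operatorname{vol}\Sigma$ give $n\gtrsim1$.

By (1.1), $\partial_t(g,k)$ is bounded in $\mathcal H^{s-1}$. Take difference quotients of (1.3) in time. Both $H^{s-2}\cdot H^{s-1}$ and $H^{s-1}\cdot H^{2/5}$ lie in $H^{-3/5}$, which gives the bound on $\partial_t(n,Y)$.

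Since $r-2+\alpha>0$, the bound on $V\otimes V$ is the paraproduct estimate. The functions $V\otimes V$, $V\otimes\partial n$ and $\partial^2\mathfrak e$ are bounded in $H^{2/5}\subset C^{\alpha-2}$. Paralinearising (2.1) therefore gives
$$\|\mathfrak e\|_{H^{r+\alpha}}\lesssim B_\alpha\big(\|(g,k)\|_{\mathcal H^r}+\|\mathfrak e\|_{H^r}\big).$$
The case $\alpha=s-\frac32$ and interpolation bound the last term. ∎

By Sobolev embedding and (1.1),
$$\|g\|_{C^{s-3/2}}+\|\mathfrak e\|_{C^{9/10}}\lesssim1,\qquad\|\mathfrak e\|_{C^{6/5}}\lesssim B,\qquad\|\partial_{t,x}F\|_{C^{\alpha-1}}\lesssim B_\alpha.\tag{2.2}$$

When a second controlled solution is present, we mark it with a tilde, write $\delta$ for differences, and let $B$ be the sum for the two solutions.

**Lemma 2.2.** For $-\frac12\le\sigma\le\frac{21}{22}$ we have $\|Vf\|_{H^{\sigma-5/11}}\lesssim B\|f\|_{H^\sigma}$. Moreover,
$$\|\delta\mathfrak e\|_{H^{23/22}}\lesssim B\|\delta(g,k)\|_{\mathcal H^{1/2}}.$$

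*Proof.* Since $\frac7{11}s+\frac4{11}\cdot\frac34>\frac32+\frac1{40}$, interpolation between $L^2$ and $L^\infty$ gives
$$\mu^{-1}\|V_\mu\|_{L^{22/7}}+\|F_\mu\|_{L^{22/7}}\lesssim B\mu^{-3/2-1/40}.\tag{2.3}$$
Take $\sigma=\frac{21}{22}$, so that $H^\sigma\subset L^{11/2}$. Then (2.3) handles the paraproduct in which $V$ has the higher frequency. The other two lose only $\frac14$ of a derivative. Duality and interpolation give the remaining $\sigma$.

Now subtract the equations for $n$, then $Y$, then $\ell$. Up to factors $F$, the right sides consist of linear terms, of $V\delta V\in H^{-21/22}$, and of products in $H^{1/2}\cdot H^{2/5}$, $H^{-1/2}\cdot H^{7/5}$ or $H^{s-1}\cdot H^{1/22}$. All of these lie in $H^{-21/22}$. ∎

### 2.2 The local system

Take a partition of unity $\{\zeta\}$ subordinate to finitely many charts. In each chart fix a neighbourhood $\Omega$ of $\operatorname{supp}\zeta$ and a cutoff $\chi$ equal to 1 near $\overline\Omega$. Extend $(g,n,Y)$ from a neighbourhood of $\operatorname{supp}\chi$ to $\mathbb R^3$ by interpolating with the Minkowski values. Put
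$$D=\partial_t-Y\cdot\partial,\qquad\mathbf W=(\mathbf u,\mathbf v)=(\chi g^{ij},2\chi k^{ij}).$$

We treat two cases together on a subinterval $J\subset I$.

| | $W^0=(u,v)$ | $(m,y)$ | $\sigma$ | $\varsigma$ | $\mathcal N(t)$ |
|---|---|---|---|---|---|
| Case I | $\mathbf W$ | $\chi(n,Y)$ | $r\ge s$ | $1/4$ | $\mathcal H^r$ norm of $(g,k)$ |
| Case II | $\mathbf W-\tilde{\mathbf W}$ | $\chi\,\delta(n,Y)$ | $1/2$ | $5/11$ | $\mathcal H^{1/2}$ norm of $\delta(g,k)$ |

Put $\mathcal N=\sup_J\mathcal N(t)$. In Case I, the norms whose index involves $r$ may carry a dyadic weight $w_\lambda$ with $w_1=1$ and $1\le w_{2\lambda}/w_\lambda\le2^{1/1000}$. The tame estimates above and below are unchanged, because the weight falls on the highest frequency. In Case II, $w=1$.

Raising indices in (1.1) gives
$$\begin{aligned}Du^{ij}&=nv^{ij}-g^{il}\partial_ly^j-g^{jl}\partial_ly^i+f_1,\\ Dv^{ij}&=ng^{ab}\partial_a\partial_bu^{ij}+n\chi\mathcal Q-2g^{ia}g^{jb}\partial_a\partial_bm+f_2.\end{aligned}\tag{2.4}$$
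In Case I, $\mathcal Q=\partial g^{-1}*\partial g^{-1}+k*k$. In Case II, $\mathcal Q$ is the difference of the two such expressions, both contracted with $g$, plus $\delta g^{ab}\partial_a\partial_b\tilde g^{ij}$. In both cases,
$$\|(f_1,f_2)\|_{\mathcal H^\sigma}+\|\chi\mathcal Q\|_{H^{\sigma-1-\varsigma}}+\|(m,y)\|_{H^{\sigma+1-\varsigma}}\lesssim B\mathcal N.\tag{2.5}$$

The last two bounds follow from Lemmas 2.1 and 2.2, using $\delta g\,\partial V=\partial(\delta g\,V)-V\partial\delta g$. For the first bound in Case I, we have $f_1=F$ and $f_2=F\cdot(V\otimes\partial\mathfrak e,V,\partial\mathfrak e,1)$, and
$$\|V\partial\mathfrak e\|_{H^{r-1}}\lesssim\|\partial\mathfrak e\|_\infty\|V\|_{H^{r-1}}+\|V\|_{C^{-1/4}}\|\mathfrak e\|_{H^{r+1/4}}\lesssim B\mathcal N.$$
In Case II, the terms containing $\delta\mathfrak e$ are covered by $\frac{23}{22}+(s-1)-\frac32>\frac12$. The others are covered by $\partial\mathfrak e\in H^{s-1/4}$ and $H^{1/2}\cdot H^{s-5/4}\subset H^{-1/2}$.

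Define the constraint operator
$$\mathcal Cu=(\partial_au^{ab},\ g_{ij}\partial_cu^{ij}).$$
The kernel of its symbol is the two-dimensional space of TT tensors. By (1.2),
$$\begin{gathered}\partial_ag^{ab}=-\tfrac12g^{ab}\partial_a\ell+F,\qquad g_{ij}\partial_cg^{ij}=-\partial_c\ell+F,\\ \partial_ak^{ab}=F\cdot(V\otimes V,V),\qquad g_{ij}k^{ij}=t.\end{gathered}\tag{2.6}$$
Lemmas 2.1 and 2.2 then give
$$\|(\mathcal Cu,\mathcal Cv)\|_{\mathcal H^{\sigma-\varsigma}}\lesssim B\mathcal N.\tag{2.7}$$

### 2.3 Frequency localisation

Let $Q_\lambda$ be a smooth multiplier at frequency $\sim\lambda$. We have
$$[Q_\lambda,F]f=[Q_\lambda,F]f_{\sim\lambda}+Q_\lambda(F_{\sim\lambda}f_{\ll\lambda})+\sum_{\mu\gg\lambda}Q_\lambda(F_{\sim\mu}f_\mu).$$
The first term is $O(\lambda^{-a}\|F\|_{C^a}\|f_{\sim\lambda}\|_2)$ in $L^2$. Hölder's and Bernstein's inequalities applied to the other two give three estimates.

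**(K1)** For $0<a\le1$, $b\ge0$ and $\tau+a>0$, reading $C^0$ as $L^\infty$ and $C^1$ as Lipschitz,
$$\|\lambda^{\tau+a}[Q_\lambda,F]f\|_{\ell^2L^2}\lesssim\|F\|_{C^a}\|f\|_{H^\tau}+\|\partial F\|_{H^{\tau+a+b-1}}\|f\|_{C^{-b}}.$$

**(K2)** For $-\frac32\le\tau\le\frac1{22}$, by (2.3),
$$\|[Q_\lambda,F]f\|_2\lesssim B\lambda^{-\tau-6/11}\|f\|_{H^\tau}.$$

**(K3)** For $F=n,Y$ and $-\frac32\le\tau\le0$, by the $H^{s+3/4}$ bound in Lemma 2.1,
$$\|\lambda^{\tau+1}[Q_\lambda,F]f\|_{\ell^2L^2}\lesssim B\|f\|_{H^\tau}.$$

Let $W=(u,v)$ be any pair of symmetric tensors with spatial spectrum in $|\xi|\sim\lambda$. Define its amplitude and its defect by
$$|W|_p=\lambda\|u\|_p+\|v\|_p,$$
$$[W]_p=\lambda\|(Du-nv,\ \mathcal Cu)\|_p+\|(Dv-ng^{ab}\partial_a\partial_bu,\ \mathcal Cv)\|_p.$$

**Definition.** $W$ is a **$\lambda$-wave of size $A$ and loss $\varsigma$** if $|W|_2\lesssim A$ and $[W]_2\lesssim\lambda^\varsigma B(t)A$ on $J$.

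Truncating the coefficients at frequency $\lambda$ changes $[W]_p$ by $O(\lambda^{1/4}B|W|_p)$. Bernstein's inequality therefore gives
$$[W]_\infty\lesssim\lambda^{3/2}\big([W]_2+\lambda^{1/4}B|W|_2\big).\tag{2.8}$$

**Lemma 2.3.** $Q_\lambda W^0$ is a $\lambda$-wave of size $A_\lambda=\lambda^{1-\sigma}w_\lambda^{-1}\mathcal N$ and loss $\varsigma$. Also, $[\mathbf W_\lambda]_2\lesssim\lambda^{1-\alpha}B_\alpha\lambda^{1-s}$.

*Proof.* Apply $Q_\lambda$ to (2.4) and to $(\mathcal Cu,\mathcal Cv)$, and use (2.5) and (2.7). In Case I, bound the commutators by (K1) with $a=\alpha=\frac34$ and $(\tau,b)=(r-1,1-\alpha)$ or $(r-2,2-\alpha)$. In Case II use (K2). For the last claim, repeat Case I with $r=s$ and general $\alpha$ in Lemma 2.1. ∎

In particular,
$$|\mathbf W_\mu|_\infty\lesssim\min(\mu^{1/4}B,\ \mu^{5/2-s}),\qquad[\mathbf W_\mu]_\infty\lesssim\mu^{4/5}B.\tag{2.9}$$

## 3. Strichartz estimates

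**Lemma 3.1.** Suppose $\int_IB_\alpha\lesssim1$, and put $\varsigma_\alpha=\frac{2-\alpha}{2+\alpha}$. If $|W|_2\lesssim A$ and $[W]_2\lesssim\lambda^{\varsigma_\alpha}B_\alpha A$, then
$$\big\||W|_\infty\big\|_{L^2_t}\lesssim\lambda^{1+\varsigma_\alpha/2}\lambda^{0+}A.$$

*Proof.* This is the subdivision argument of [Ta]. Extend $1/n$, $Y/n$ and $g^{ab}$ in time by repeated reflection, and regularise them at scale $\varrho=\lambda^{-2/(2+\alpha)}$. Use $P_{\le1/\varrho}$ in space and convolution in time.

By (2.2), the regularisation error is $O(\varrho^\alpha)$ in $L^1L^\infty$. Derivatives of order $j=1,2$ of the new coefficients are $O(\varrho^{\alpha-j})\lesssim\lambda^{j\varsigma_\alpha}$ in the same norm.

Let $\bar T$ and $\bar g$ be the regularised $n^{-1}D$ and $g$. Since $\lambda\varrho^\alpha=\lambda^{\varsigma_\alpha}$,
$$\|\partial(\bar Tu-v)\|_{L^1L^2}+\|\bar Tv-\bar g^{ab}\partial_a\partial_bu\|_{L^1L^2}\lesssim\lambda^{\varsigma_\alpha}A.$$
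Divide time into $O(\lambda^{\varsigma_\alpha})$ intervals, each of length at most $\lambda^{-\varsigma_\alpha}$ and each carrying at most a fraction $\lambda^{-\varsigma_\alpha}$ of all these $L^1$ bounds.

On each interval, the energy inequality and Theorem A apply to the homogeneous system. Duhamel's formula then bounds $|W|_\infty$ in $L^p_t$ by $\lambda^{3/2-1/p}A$. Sum the $p$-th powers and take $p$ close to 2. ∎

**Proposition 3.2.** Every controlled solution satisfies $\int_IB^2\lesssim1$. Every $\lambda$-wave of size $A$ and loss $5/11$ satisfies
$$\big\||W|_\infty\big\|_{L^2_t}\lesssim\lambda^{27/22}\lambda^{0+}A.\tag{3.1}$$

*Proof.* We have $1-\alpha\le\varsigma_\alpha$. By Lemmas 2.3 and 3.1, a bound for $B_\alpha$ in $L^1$ gives a bound for $B_{\alpha'}$ in $L^2$ whenever $\alpha'<s-1-\varsigma_\alpha/2$.

The function $\alpha+\varsigma_\alpha/2$ is increasing, and at $\alpha=\frac34$ it equals $\frac{43}{44}<s-1$. Starting from $\alpha=s-\frac32$, we therefore reach $\frac34$ in finitely many steps. Finally, $\varsigma_{3/4}=\frac5{11}$. ∎

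## 4. The trilinear estimate

Let $W_j=(u_j,v_j)$ have frequencies $\lambda_1\lesssim\lambda_2\sim\lambda_3$. Let $Z_j$ be one of the tensors $\lambda_j^{1-l}\partial^lu_j$ or $\lambda_j^{-l}\partial^lv_j$, with $l\le2$. Consider any complete contraction
$$\mathcal T=\int_J\int n\;Z_1*Z_2*Z_3\,dx\,dt.$$
Put $(p_1,p_2,p_3)=(\infty,2,2)$, $a_j(t)=|W_j|_{p_j}$ and $b_j(t)=[W_j]_{p_j}$.

**Lemma 4.1.**
$$|\mathcal T|\lesssim\frac{\lambda_3^{0+}}{\lambda_1}\Big(\sup_Ja_1a_2a_3+\int_J\big(\lambda_3^{4/7}Ba_1a_2a_3+b_1a_2a_3+a_1b_2a_3+a_1a_2b_3\big)dt\Big).$$

*Proof.* By Hölder's inequality we may assume $\lambda_1\gg\lambda_3^{4/7}$.

*Step 1: freezing the coefficients.* Let $\varrho=\lambda_3^{-4/7}$. Choose a Schwartz function $\varphi$ with compact Fourier support and $\sum_{q\in\mathbb Z^3}\varphi(x-q)^3=1$. Put $\varphi_q=\varphi(x/\varrho-q)$.

Let $g_q^{-1}(t)$, $n_q(t)$ and $Y_q(t)$ be the values of $P_{\le1/\varrho}g^{-1}$, $n$ and $Y$ at $x=\varrho q$. They differ from the true coefficients by $O(\varrho^{3/4}B\langle x/\varrho-q\rangle)$, and $|\partial_tg_q|\lesssim\varrho^{-1/4}B$.

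The amplitudes of $\varphi_qW_j$ have $\ell_q^{p_j}$ norm $O(a_j)$. Their defects, taken with the frozen coefficients, have $\ell_q^{p_j}$ norm
$$\lesssim b_j+(\varrho^{-1}+\lambda_3\varrho^{3/4}B)a_j\lesssim b_j+\lambda_3^{4/7}Ba_j.$$
Replacing $\mathcal T$ by the sum of the frozen forms costs $\int(\varrho^{3/4}B+(\varrho\lambda_1)^{-1})a_1a_2a_3$, which is allowed. So it suffices to treat coefficients that depend only on $t$.

*Step 2: half waves.* Let $\Pi(\xi)$ be the orthogonal projector onto TT tensors, and put $\hat\psi_j^\pm=\Pi(\hat v_j\pm i|\xi|_g\hat u_j)$. The symbol $1-\Pi$ factors through the symbol of $\mathcal C$. Hence discarding the non-TT part of $W_j$ changes its amplitude by $O(b_j/\lambda_j)$. Also,
$$\|(\partial_t-Y\cdot\partial\mp in|\nabla|_g)\psi_j^\pm\|_{p_j}\lesssim b_j+|\partial_tg|a_j.\tag{4.1}$$

We are left with finitely many terms $\int_Jn\Lambda_m\,dt$, where
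$$\Lambda_m=\int_{\xi_1+\xi_2+\xi_3=0}m(\xi)\big(\hat\psi_1^{\pm_1}(\xi_1),\hat\psi_2^{\pm_2}(\xi_2),\hat\psi_3^{\pm_3}(\xi_3)\big).$$
The symbol $m$ is smooth in $g$ and in the $\xi_j/\lambda_j$. It is a scalar multiple of a complete contraction of the three TT tensors $h_j=\Pi(\xi_j)\hat\psi_j$ with copies of the $\xi_i/\lambda_i$.

*Step 3: the null structure.* Suppose all three lines $\mathbb R\xi_j$ lie within angle $\theta$ of one axis. We claim that $|m|\lesssim\theta^2$.

Use an orthonormal frame with first vector along the axis, and let $A,A'\in\{2,3\}$. For $|h_j|\le1$, the TT condition gives
$$h_j^{1A}=O(\theta),\qquad h_j^{11}=O(\theta^2),\qquad h_j^{22}+h_j^{33}=O(\theta^2).$$
A complete contraction is a product of chains $\xi\cdot h\cdots h\cdot\xi$ and of traces.

The vector $h_j\xi_i/\lambda_i$ is $O(\theta)$, and its first component is $O(\theta^2)$. So every chain containing some $h_j$ is $O(\theta^2)$.

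If there is no such chain, the contraction contains either $\operatorname{tr}h_j=0$ or $\operatorname{tr}(h_1h_2h_3)$. Up to $O(\theta^2)$, the latter involves only the blocks $h_j^{AA'}$. A product of three symmetric traceless $2\times2$ matrices has trace zero. This proves the claim.

*Step 4: division by the resonance function.* Let $\Phi=\sum\pm_j|\xi_j|_g$ and $\theta_0=\lambda_1^{-1/2}$. Decompose $m$ smoothly and dyadically in the angle $\theta\ge\theta_0$ between $\mathbb R\xi_1$ and $\mathbb R\xi_2$. Let $m_0$ be the remaining piece, where the angle is $O(\theta_0)$.

For each $\theta$, decompose the direction of $\xi_2$ into caps of width $\theta$. Each $\xi_j$ then lies in a box of dimensions $\lambda_j\times\theta\lambda_j\times\theta\lambda_j$. Call a symbol *adapted* if all its derivatives, including those in $g$, are bounded after the $\xi_1$ and $\xi_2$ boxes are rescaled to unit size.

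An adapted symbol has an integrable kernel, so it defines a bounded form on $L^\infty\times L^2\times L^2$. The caps are summed by Cauchy–Schwarz in the two $L^2$ factors.

By Step 3 and Taylor's formula, $m/\theta^2$ is adapted on each piece. By Heron's formula,
$$\prod_{\pm,\pm}\big(|\xi_1|_g\pm|\xi_2|_g\pm|\xi_3|_g\big)=-4|\xi_1\wedge\xi_2|_g^2.$$
Up to sign, $\Phi$ is one of the four factors. Two of the factors are $\lambda_3$ times an adapted symbol. The other two are $\lambda_1$ times an adapted symbol, because
$$|\xi_3|_g-|\xi_2|_g=\frac{\langle\xi_1,\xi_1+2\xi_2\rangle_g}{|\xi_2|_g+|\xi_3|_g}.$$
On a piece with angle $\sim\theta$, the quantity $|\xi_1\wedge\xi_2|_g^2/(\lambda_1\lambda_3\theta)^2$ is adapted and bounded below. Thus $\lambda_1\theta^2/\Phi$ is adapted.

It follows that $m=m_0+\Phi m_1$. The forms with symbols $m_0$, $m_1$ and $\partial_gm_1$ all have norm $O(\lambda_1^{-1}\log\lambda_1)$.

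Finally, $\frac d{dt}\Lambda_{m_1}$ equals $in\Lambda_{\Phi m_1}$, up to the errors in (4.1) and a term containing $\partial_tg\,\partial_gm_1$. The terms with $Y$ cancel because $\sum\xi_j=0$. Integration in time proves the lemma. ∎

Combining Lemma 4.1 with (2.8), (3.1) and Hölder's inequality gives the following.

**Corollary 4.2.** Let the $W_j$ be waves of sizes $A_j$ and loss $5/11$. Suppose $W_1$ has loss $\varsigma_1\in[\frac14,\frac5{11}]$. Then
$$|\mathcal T|\lesssim\lambda_3^{0+}\min\big\{\lambda_1^{27/22},\ \lambda_3^{4/7}\lambda_1^{5/22}+\lambda_1^{1/2+\varsigma_1}\big\}A_1A_2A_3.\tag{4.2}$$
If $W_1=Q_\mu\mathbf W$, then $A_1=\mu^{1-s}$ and $\varsigma_1=\frac14$, so
$$|\mathcal T|\lesssim\lambda_3^{0+}\min\big\{\mu^{1/4},\ \lambda_3^{4/7}\mu^{-3/4}+\mu^{-5/22}\big\}A_2A_3.\tag{4.3}$$

## 5. Transport along null geodesics

Estimate (4.3) gains a power only when $\mu>\lambda_3^{16/21}$. Lower frequencies will be absorbed into the energy.

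### 5.1 Symbols

Fix a large $\lambda$, and put
$$\nu=\lambda^{7/9},\qquad\nu'=\lambda^{9/10},\qquad\theta_\mu=\mu^{-0.126}.$$
Define the truncated coefficients
$$\gamma^{ab}=P_{\le\nu}g^{ab},\qquad\kappa=P_{\le\nu}\mathbf v,\qquad(N,X)=P_{\le\nu'}(n,Y),\qquad D_\lambda=\partial_t-X\cdot\partial,$$
and the symbols
$$\rho=(\gamma^{ab}\xi_a\xi_b)^{1/2},\qquad\hat\xi=\xi/\rho,\qquad\omega=\partial_\xi\rho,\qquad p=X\cdot\xi+N\rho.$$

For $|\xi|\sim\lambda$, write $a\in\mathcal S(m)$ if
$$|\partial_x^\beta\partial_\xi^{\beta'}a|\lesssim m\,\lambda^{0.9|\beta|-0.902|\beta'|}\quad\text{for all }\beta,\beta'.$$
Note that $\lambda\theta_\nu=\lambda^{0.902}$. We use the left quantisation. The $S_{0.902,\,0.9}$ calculus, with its integral remainder formulas, gives the following rules.

- If $a\in\mathcal S(m)$, then $\mathrm{Op}(a)=O(m)$ on $L^2$.
- If $\partial_\xi^Ka\in\mathcal S(m_1)$ and $\partial_x^Kb\in\mathcal S(m_2)$, then
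$$\mathrm{Op}(a)\mathrm{Op}(b)=\sum_{|\beta|<K}\frac{(-i)^{|\beta|}}{\beta!}\mathrm{Op}(\partial_\xi^\beta a\,\partial_x^\beta b)+O(m_1m_2).$$
- If $\partial_x^K\partial_\xi^Ka\in\mathcal S(m)$, the expansion of $\mathrm{Op}(a)^*$ to order $K$ has error $O(m)$.

These operators preserve spatial supports and frequency annuli, up to slight enlargement and $O(\lambda^{-\infty})$ errors. We call such errors *negligible*, and we suppress cutoffs to $|\xi|\sim\lambda$.

Call $a$ **tame** if
$$(\lambda\partial_\xi)^ja\in\mathcal S(1)\ \ (j\le2),\qquad\partial_{t,x}a\in\mathcal S(\lambda^{1/5}B),\qquad\partial_x^2a\in\mathcal S(\lambda B^2).$$
Smooth functions of tame symbols are tame. By (2.2) and Lemma 2.1, $\gamma$, $N$ and $X$ are tame, and $\partial_x(N,X)\in\mathcal S(B)$. By (2.2) and (2.9),
$$(\partial\gamma,\kappa)\in\mathcal S(\lambda^{1/5}B),\qquad\partial_{t,x}(\partial\gamma,\kappa)\in\mathcal S(\nu^{5/4}B)\subset\mathcal S(\lambda B).\tag{5.1}$$

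Apply $P_{\le\nu}$ to (2.6) and to the first equation of (2.4). Since $\|[P_{\le\nu},F]f\|_\infty\lesssim\|F\|_{C^{2/5}}\|f\|_{C^{-1/4}}$, we obtain
$$D_\lambda\gamma-N\kappa,\quad\partial_a\gamma^{ab},\quad\gamma_{ab}\partial\gamma^{ab},\quad\gamma_{ab}\kappa^{ab}\ \in\ \mathcal S(B)\quad\text{on }\Omega.\tag{5.2}$$

Finally, put
$$L=\partial_t-\partial_\xi p\cdot\partial_x,\qquad\mathsf H=L+\partial_xp\cdot\partial_\xi,\qquad\Gamma_j=\tfrac12N\hat\xi_a\hat\xi_b\,\partial_j\gamma^{ab}.$$
Then $\partial_{x^j}p=\rho\Gamma_j+\mathcal S(\lambda B)$.

### 5.2 A primitive for each dyadic piece

For symbols homogeneous of degree 0 in $\xi$, write $z\in S_\mu(m)$ if
$$|\partial_x^\beta\partial_\xi^{\beta'}z|\lesssim m\,\mu^{|\beta|}\theta_\mu^{-|\beta'|}\quad\text{on }|\xi|=1.$$
Then $S_\mu(m)\subset\mathcal S(m)$ for $\mu\le\nu$. A superscript $(\mu)$ means that $(\gamma,N,X)$ is replaced by $P_{\le\mu}(g^{-1},n,Y)$.

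**Lemma 5.1.** For large $\mu$ there are real symbols $z_{j,\mu}$ such that
$$z_{j,\mu}\in S_\mu\big(\min(\mu^{3/2-s},\mu^{-3/4}B)\log\mu\big),\qquad\partial_tz_{j,\mu}\in S_\mu(\mu^{1/4}B\log\mu),$$
$$L^{(\mu)}z_{j,\mu}=\tfrac12(N\hat\xi_a\hat\xi_b)^{(\mu)}\partial_j\mathbf u_\mu^{ab}+S_\mu(\mu^{-\epsilon}B^2).$$

*Proof.* We drop the superscripts and write $\theta=\theta_\mu$. First regard $(\gamma,\xi)$ as parameters. For $|\eta|\sim\mu$, let $\varpi$ be the component of $\hat\xi$ that is $\gamma$-orthogonal to $\eta$. Put
$$|\eta_\perp|^2=|\eta|_\gamma^2-(\omega\cdot\eta)^2=|\eta|_\gamma^2|\varpi|_\gamma^2.$$
Let $\mathcal M_{ab}$ be the Fourier multiplier with symbol
$$\frac{\varpi_a\varpi_b}{|\eta_\perp|^2+\theta^2\mu^2},$$
cut off to $|\eta|\sim\mu$.

Decompose dyadically in $|\eta_\perp|\sim\vartheta\mu$ for $\theta\le\vartheta\le1$, with a last piece $|\eta_\perp|\lesssim\theta\mu$. Each piece is $\mu^{-2}$ times a bump function on a box of dimensions $\mu\times\vartheta\mu\times\vartheta\mu$. The kernel $\mathcal K$ therefore satisfies
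$$\int|\partial_{\gamma,\xi}^i\partial_y^l\mathcal K(y)|\,\langle\theta\mu y\rangle\,dy\lesssim\theta^{-i}\mu^{l-2}\log\mu.\tag{5.3}$$

Define
$$z_{j,\mu}=-\tfrac12\mathcal M_{ab}\,\partial_j(\mathbf v_\mu+\omega\cdot\partial\mathbf u_\mu)^{ab},$$
where $\gamma$ is evaluated at $(t,x)$ after the multiplier is applied. The size bounds follow from (2.9) and (5.3).

For constant coefficients and zero defect,
$$L(v+\omega\cdot\partial u)=N\big(\gamma^{ab}\partial_a\partial_b-(\omega\cdot\partial)^2\big)u,$$
and the operator on the right has symbol $-N|\eta_\perp|^2$. In our situation there are three errors.

- Derivatives falling on the parameter $\gamma$ give $S_\mu(\theta^{-1}\mu^{-1/2}B^2\log\mu)$.
- The coefficients at $x$ and $x-y$ differ by $O(|y|\mu^{1/4}B)$. By (5.3) this gives the same bound.
- The defect (2.9) gives $S_\mu(\mu^{-1/5}B\log\mu)$.

Up to these errors,
$$Lz_{j,\mu}=\tfrac12N\big(\varpi_a\varpi_b-\theta^2\mu^2\mathcal M_{ab}\big)\partial_j\mathbf u_\mu^{ab}.$$
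Since $\varpi-\hat\xi$ is parallel to $\eta$, replacing $\varpi$ by $\hat\xi$ costs $O(\|\partial_a\mathbf u_\mu^{ab}\|_\infty)=O(\mu^{-1/5}B)$. The last term lies in $S_\mu(\theta^2\mu^{1/4}B\log\mu)$, and $\theta^2\mu^{1/4}=\mu^{-0.002}$. ∎

### 5.3 The transport equation

**Lemma 5.2.** Let $f^j(\gamma,\xi)$ be real, smooth and homogeneous of degree 0 in $\xi$. There is a real tame symbol $\phi$ with $|\phi|\le\frac1{10}$ and
$$\mathsf H\phi+f^j\Gamma_j\in\mathcal S(B^2)\quad\text{on }\Omega.$$

*Proof.* It suffices to arrange
$$L\phi+c^j\Gamma_j\in\mathcal S(B^2),\qquad c^j=f^j+\rho\,\partial_{\xi_j}\phi.$$
Let $E_\mu c(\xi)=\int c(\xi/|\xi|+\theta_\mu y)\varphi(y)\,dy$, where $\varphi$ is an even mollifier. For dyadic $\mu_0\le\mu\le\nu$, with $\mu_0$ a large constant, define inductively
$$c_\mu^j=E_\mu\big[f^j(\gamma^{(\mu)},\xi)+\rho^{(\mu)}\partial_{\xi_j}\phi_{<\mu}\big],\qquad\phi_\mu=-c_\mu^jz_{j,\mu}.$$
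Here $\phi_{<\mu}$ is the sum of the earlier pieces, and $\phi$ is the sum of all of them.

*Bounds.* Fix $K$, and let
$$\mathfrak m_\mu=\max_{|\beta|\le K}\mu^{-|\beta|}\sup_{x,\,|\xi|=1}\Big(|\partial_x^\beta\partial_\xi\phi_{<\mu}|+\mu^{-2/5}B^{-1}|\partial_x^\beta\partial_{t,x}\partial_\xi\phi_{<\mu}|\Big).$$
Every $\xi$ derivative of $c_\mu$ can be put on the mollifier, at a cost $\theta_\mu^{-1}$. Since $0.126+\frac14<\frac25-\frac1{50}$, Lemma 5.1 gives
$$\mathfrak m_{2\mu}\le\mathfrak m_\mu+C_K\mu^{-1/50}(1+\mathfrak m_\mu).$$
So $\mathfrak m_\mu$ is bounded. Consequently $c_\mu\in S_\mu(1)$ and $\partial_{t,x}c_\mu\in S_\mu(\mu^{2/5}B)$, and $\phi_\mu$ obeys the same size bounds as $z_{j,\mu}$.

Because $3\cdot0.126<s-\frac32$, up to three $\xi$ derivatives of $\phi_\mu$ are summable in $\mu$. Also $\nu^{1/4}\log\nu\lesssim\lambda^{1/5}$ and $\nu^{5/4}\log\nu\lesssim\lambda$. Thus $\phi$ is tame, and it is small if $\mu_0$ is large.

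*The equation.* The terms $(L-L^{(\mu)})\phi_\mu$ and $(L^{(\mu)}c_\mu^j)z_{j,\mu}$ lie in $\mathcal S(\mu^{-1/3}B^2)$. On $\Omega$, $\partial\gamma$ equals $\sum_{\mu_0\le\mu\le\nu}\partial\mathbf u_\mu$ up to $\mathcal S(1)$. Lemma 5.1 therefore gives
$$L\phi+c^j\Gamma_j=\tfrac12\sum_\mu\big[c^jN\hat\xi_a\hat\xi_b-c_\mu^j(N\hat\xi_a\hat\xi_b)^{(\mu)}\big]\partial_j\mathbf u_\mu^{ab}+\mathcal S(B^2).$$
The bracket has three contributions.

- Changing the truncation of the coefficients costs $\mu^{3/2-s}$.
- The tail $\partial_\xi(\phi-\phi_{<\mu})$ costs $\theta_\mu^{-1}\mu^{3/2-s}\log\mu$.
- The operator $1-E_\mu$ costs $\theta_\mu^2$, by evenness of $\varphi$ and the bound on $\partial_\xi^3\phi_{<\mu}$.

So the bracket lies in $\mathcal S(\theta_\mu^2)$. The sum is in $\mathcal S(B)$, because $\sum\theta_\mu^2\mu^{1/4}<\infty$. ∎

## 6. The energy estimate at one frequency

Put $G(u,v)=\gamma_{ia}\gamma_{jb}u^{ij}v^{ab}$ and $h=\sum_{\nu<\mu\le\nu'}\mathbf u_\mu$. For a pair $W=(u,v)$, define
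$$R_1=D_\lambda u-Nv,$$
$$R_2=D_\lambda v-N(\gamma^{ab}+h^{ab})\partial_a\partial_bu-N(\partial\gamma*\partial u+\kappa*v).$$
The last two terms are any fixed contractions with respect to $\gamma$.

**Proposition 6.1.** Let $W$ be a real $\lambda$-wave of size $A$ and loss $5/11$, with $\lambda$ large. There is a real $\lambda$-wave $W^\sharp=(u^\sharp,v^\sharp)$ of the same size and loss with the following properties. It has spectrum in $\lambda/8\le|\xi|\le8\lambda$, it is negligible outside $\Omega$, and $|W^\sharp(t)|_2\lesssim|W(t)|_2$. For $t_1,t_2\in J$,
$$|\zeta P_\lambda W(t_2)|_2^2\lesssim|W(t_1)|_2^2+\int_JB^2|W|_2^2\,dt+\lambda^{-\epsilon}A^2+|\mathcal R|,$$
where
$$\mathcal R=\int_{t_1}^{t_2}\!\!\int\big(G(R_2,v^\sharp)+\gamma^{ab}G(\partial_aR_1,\partial_bu^\sharp)\big)\,dx\,dt.$$

*Proof.* Write $\equiv$ for equality on $\Omega$ up to $L^2$ errors $O(B^2|W|_2+\lambda^{-\epsilon}B^2A)$.

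We use one rule repeatedly. Commuting tame operators with each other or with $\lambda^{-1}\partial$, or replacing an adjoint by its leading term, makes a relative error $O(\lambda^{-0.7}B)$. Any relative error $O(\lambda^{-6/11}B)$ may be discarded in a term of size $\lambda^{5/11}BA$.

*Step 1: diagonalisation.* Put $\Lambda=\mathrm{Op}(\rho)$ and
$$\psi=v+i\Lambda u,\qquad\mathcal F=R_2+Nh^{ab}\partial_a\partial_bu+i\Lambda R_1.$$
Since $\lambda\nu^{-3/4}=\lambda^{5/12}$, we have $\|\mathcal F\|_2\lesssim\lambda^{5/11}BA$. The calculus gives
$$\gamma^{ab}\partial_a\partial_b=-\Lambda^2-i\,\mathrm{Op}(\omega\cdot\partial_x\rho)+O(\lambda B^2),$$
$$[D_\lambda,\Lambda]=\mathrm{Op}(D_\lambda\rho)+O(\lambda B),\qquad[\Lambda,N]=O(B).$$
Express $u$ and $v$ through $\psi$ and $\bar\psi$, and use (5.2). This yields
$$(\partial_t-i\,\mathrm{Op}(p))\psi\equiv\mathrm{Op}(Nb)\psi+\mathrm{Op}(Nb')\bar\psi+\mathcal F.$$
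The matrices $b$ and $b'$ are real, homogeneous of degree 0 in $\xi$, and linear in $(\partial\gamma,\kappa)$. They are built by tensor operations from $\gamma$, $\hat\xi$, $\partial\gamma$ and $\kappa$.

Put $q=b'/(2i\rho)$ and $\Psi=\psi+\mathrm{Op}(q)\bar\psi$. We have $q\in\mathcal S(\nu/\lambda)$. By (5.1), also $q,\lambda\partial_\xi q\in\mathcal S(\lambda^{-4/5}B)$ and $\partial_{t,x}q\in\mathcal S(B^2)$. Moreover,
$$\partial_t\bar\psi=i\,\mathrm{Op}(X\cdot\xi-N\rho)\bar\psi+O(\lambda^{5/11}BA).$$
The correction therefore cancels the $\bar\psi$ term:
$$(\partial_t-i\,\mathrm{Op}(p))\Psi\equiv\mathrm{Op}(Nb)\Psi+\mathcal F.\tag{6.1}$$

*Step 2: the subprincipal form.* By (5.2), on $\Omega$,
$$LG-(\partial_x\cdot\partial_\xi p)G+N(Gb+b^TG)=2N\mathfrak c+\mathcal S(B).$$
Here $\mathfrak c$ is a real symmetric bilinear form. It is linear in $(\partial\gamma,\kappa)$ and is built by tensor operations.

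Normalise $\gamma$ to the identity and $\hat\xi$ to $dx^1$, and restrict $\mathfrak c$ to the TT plane. This restriction is equivariant under the stabiliser $O(2)$. The traceless part of a symmetric form on the TT plane has rotation weight 4, whereas $(\partial\gamma,\kappa)$ contains only weights at most 3. Hence $\mathfrak c=c_0G$ on the TT plane, where $c_0$ is an $O(2)$-invariant linear functional.

Such functionals are spanned by $\partial_1\gamma^{11}$, $\kappa^{11}$, and the three quantities $\partial_a\gamma^{a1}$, $\partial_1\gamma^{aa}$, $\kappa^{aa}$. The last three are controlled by (5.2). Also
$$\mathsf H\log\rho=\tfrac12N\kappa^{ab}\hat\xi_a\hat\xi_b+\mathcal S(B).$$
So there are universal constants $c_1,c_2$ such that, on $\Omega$,
$$Nc_0=c_1\omega^j\Gamma_j+c_2\mathsf H\log\rho+\mathcal S(B).$$

*Step 3: the energy.* Apply Lemma 5.2 with $f^j=\rho\xi_j/|\xi|^2$ to obtain $\phi$, and with $f^j=c_1\omega^j$ to obtain $\phi'$. The first choice gives $\mathsf H\log(e^\phi|\xi|)\in\mathcal S(B^2)$ on $\Omega$.

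Take a cutoff $\varphi$ equal to 1 on $[\frac14,4]$ and supported in $[\frac16,6]$. Define
$$a=\zeta(x)\,\varphi(e^\phi|\xi|/\lambda)\,e^{\phi'}(\rho/\lambda)^{-c_2},\qquad\Theta=\mathrm{Op}(a)\Psi,\qquad E=\int G(\Theta,\bar\Theta)\,dx.$$
Then $a$ is tame and $\mathsf Ha=-Nc_0a+\mathcal S(B^2)$. On the support of $P_\lambda$, the symbol $a$ is $\zeta$ times an elliptic tame symbol. Therefore
$$|\zeta P_\lambda W|_2^2\lesssim E+\lambda^{-\epsilon}A^2,\qquad E\lesssim|W|_2^2.\tag{6.2}$$

Apply $\mathrm{Op}(a)$ to (6.1). The remainders $\partial_\xi^2a\,\partial_x^2p$, $\partial_\xi^2p\,\partial_x^2a$ and $\partial_\xi a\,\partial_x(Nb)$ all lie in $\mathcal S(B^2)$. Thus
$$(\partial_t-i\,\mathrm{Op}(p))\Theta\equiv\mathrm{Op}(N(b-c_0))\Theta+\mathrm{Op}(a)\mathcal F.$$
Expanding $\mathrm{Op}(Gp)^*$ to second order gives
$$E'=2\operatorname{Re}\langle\mathrm{Op}(N(\mathfrak c-c_0G))\Theta,\Theta\rangle+2\operatorname{Re}\langle G\,\mathrm{Op}(a)\mathcal F,\Theta\rangle+O(B^2|W|_2^2+\lambda^{-\epsilon}B^2A^2).$$

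The constraint part of the defect gives $\Theta=\mathrm{Op}(\Pi)\Theta+O(\lambda^{-6/11}BA)$, where $\Pi$ is the TT projector of $\gamma$. By Step 2, $\Pi^T(\mathfrak c-c_0G)\Pi=0$. By (5.1), the first term in $E'$ is therefore absorbed in the error.

*Step 4: the wave $W^\sharp$.* Split $a^2=a_e+a_o$ into its even and odd parts in $\xi$. Put $S=\mathrm{Op}(a_e)$ and $S'=\mathrm{Op}(i\rho a_o)$. Up to a frequency cutoff with negligible effect, define
$$u^\sharp=Su-\mathrm{Op}(ia_o/\rho)v,\qquad v^\sharp=Sv+S'u.$$
These tensors are real, and $\mathrm{Op}(a^2)\psi=v^\sharp+i\Lambda u^\sharp+O(\lambda^{-0.7}BA)$.

The matrix symbol of $W\mapsto W^\sharp$ is scalar on tensor indices and commutes with $\begin{pmatrix}0&1\\-\rho^2&0\end{pmatrix}$. Truncating the coefficients changes the defect by $O(\lambda^{5/12}BA)$, and commutators add $O(\lambda^{1/5}BA)$. So $W^\sharp$ is a wave of size $A$ and loss $5/11$.

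The same argument shows that
$$\mathrm{Op}(d)W\text{ is such a wave if }d\in\mathcal S(1)\text{ is scalar and }\partial_{t,x}d\in\mathcal S(\lambda^{2/5}B).\tag{6.3}$$

Write $(\!(f,f')\!)=\int_{t_1}^{t_2}\int NG(f,f')$. Up to $O(\lambda^{-\epsilon}A^2)$, the time integral of the source term in $E'$ is $2\mathcal R+2\mathcal I$, where
$$\mathcal I=(\!(h^{ab}\partial_a\partial_bu,\ v^\sharp)\!).$$

*Step 5: the intermediate frequencies.* It remains to show $\mathcal I\simeq0$, where $\simeq$ means equality up to $O(\lambda^{-\epsilon}A^2)$. Put $h'=\sum_{\nu<\mu\le\nu'}\mathbf v_\mu$. By (2.9),
$$|h|\lesssim\min(\lambda^{-7/12}B,\ \nu^{3/2-s}),\qquad|\partial_ah^{ab}|+|D_\lambda h-Nh'|\lesssim\lambda^{-\epsilon}B^2.$$
By the rule stated at the start, we may treat $S$ as symmetric and $S'$ as antisymmetric. We may commute them with everything except $h$, and we may replace $D_\lambda u$ by $Nv$.

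Integration by parts gives
$$\mathcal I\simeq-(\!(h^{ab}\partial_au,\ S\partial_bv+S'\partial_bu)\!).$$
Antisymmetry of $S'$ gives
$$-2(\!(h^{ab}\partial_au,S'\partial_bu)\!)\simeq(\!([S',h^{ab}]\partial_bu,\partial_au)\!).$$
The quantity $\int h^{ab}G(\partial_au,S\partial_bu)\,dx$ is $O(\lambda^{-\epsilon}A^2)$. Integrating its time derivative gives
$$-2(\!(h^{ab}\partial_au,S\partial_bv)\!)\simeq(\!(h'^{ab}\partial_au,\partial_bSu)\!)+(\!([S,h^{ab}]\partial_bv,\partial_au)\!).$$

Since $\mu\le\lambda^{0.9}$, for a large fixed $K$ we have
$$[S,\mathbf u_\mu]=\sum_{1\le|\beta|<K}\frac{(-i)^{|\beta|}}{\beta!}\,\partial^\beta\mathbf u_\mu\,\mathrm{Op}(\partial_\xi^\beta a_e)+O(\lambda^{-10}),$$
and likewise for $S'$. The symbols $\lambda\mu^{|\beta|-1}\partial_\xi^\beta a_e$ and $\mu^{|\beta|-1}\partial_\xi^\beta(\rho a_o)$ satisfy the hypothesis of (6.3).

So $\mathcal I$ reduces to $O(\log\lambda)$ forms of the type in §4. Each involves the wave $\mu^{-|\beta|}\partial^\beta\mathbf W_\mu$, with $\mu>\nu$, and two $\lambda$-waves of size $A$. Replacing $(N,\gamma)$ by $(n,g^{-1})$ makes a harmless relative error $O(\lambda^{-7/12}B)$. By (4.3), each form is bounded by
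$$\lambda^{0+}\big(\lambda^{4/7-7/12}+\nu^{-5/22}\big)A^2\lesssim\lambda^{-\epsilon}A^2.$$
Integrating $E'$ and using (6.2) completes the proof. ∎

## 7. The nonlinear estimates

**Proposition 7.1.** In Case I for smooth controlled solutions, and in Case II for any two controlled solutions,
$$\sup_I\mathcal N(t)\lesssim\mathcal N(t_0).$$

*Proof.* Let $Q_\lambda=1$ on $\lambda/16\le|\xi|\le16\lambda$. Apply Proposition 6.1 to $W=Q_\lambda W^0$ with $A=A_\lambda$. Take the contractions in $R_2$ to be the linearisation of the quadratic form $\mathcal Q$ of Case I.

We compute $(R_1,R_2)$ by applying $Q_\lambda$ to (2.4). Since $W^\sharp$ is negligible outside $\Omega$, we may write the principal coefficient as $\mathbf u^{ab}$, and write $\chi\mathcal Q$ in terms of $\mathbf W$ and $\tilde{\mathbf W}$.

Call a contribution *perturbative* if
$$\big\|w_\lambda\lambda^{\sigma-1}(\lambda R_1,R_2)\big\|_{\ell^2L^2}\lesssim B^2\mathcal N.$$

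*Commutators.* The commutators of $Q_\lambda$ with $n$ and $Y$ are perturbative. In Case I use (K1) with $a=1$ and $(\tau,b)=(r-1,\frac34)$ or $(r-2,\frac74)$. In Case II use (K3). Replacing $(n,Y)$ by $(N,X)$ is perturbative because $\lambda\nu'^{-6/5}<1$.

The commutators of $Q_\lambda$ with the metric factors in $\mathcal Q$, $g\,\partial y$ and $gg\,\partial^2m$ are also perturbative. In Case I use (K1) with $a=\frac14$ and $(\tau,b)=(r-\frac54,1)$ or $(r-\frac14,0)$. In Case II use (K2). These factors may then be replaced by their values at $\gamma$, because $\frac7{12}>\frac5{11}$.

*Lapse and shift.* The terms $\gamma^{il}\partial_lQ_\lambda y^j$ and $\gamma^{ia}\gamma^{jb}\partial_a\partial_bQ_\lambda m$ have amplitude $O(\lambda^{5/11}BA)$. In $\mathcal R$, one integration by parts produces either a divergence of $W^\sharp$ or a derivative of $\gamma$. This gains a factor $\lambda^{-6/11}B$, so their contribution is $O(\lambda^{-1/11}A^2)$.

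*Quadratic terms.* Decompose both factors of $\mathbf u^{ab}\partial_a\partial_bu$ and of $\mathcal Q$ dyadically. In Case II, for $\mu\le\mu'$, write
$$f_\mu f'_{\mu'}-\tilde f_\mu\tilde f'_{\mu'}=f_\mu\,\delta f'_{\mu'}+\delta f_\mu\,\tilde f'_{\mu'}.$$
Each piece now contains one factor from $W^0$ and one *background* factor from $\mathbf W$ or $\tilde{\mathbf W}$. In Case I we call the factor of lower frequency the background.

Only pieces whose two highest frequencies are comparable survive, where the output frequency $\lambda$ counts as one of the three. Since $Q_\lambda=1$ near the spectrum of $W^\sharp$, the terms subtracted in the definition of $R_2$ cancel two families:

- the pieces with an undifferentiated background factor of frequency at most $\nu'$;
- the pieces with a background factor $\partial\mathbf u_\mu$ or $\mathbf v_\mu$ with $\mu\le\nu$.

Every other piece contributes to $\mathcal R$ a form of the type in §4, one of whose waves is $W^\sharp$. Its coefficients are $(N,\gamma)$ in place of $(n,g^{-1})$. This is allowed in Lemma 4.1, since $\lambda^{-7/12}\lesssim\lambda_3^{4/7}/\lambda_1$.

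In Case II, $\tilde{\mathbf W}_\mu$ is a wave for the second metric. Its defect for the first metric has an extra term $\mu\,\delta_\infty|\tilde{\mathbf W}_\mu|_p$, where $\delta_\infty=\|\delta(g,n,Y)\|_\infty$. Interpolation between $H^{1/2}$ and $H^s$ gives
$$\delta_\infty\lesssim(B\mathcal N)^{3/10},\qquad|Q_{\lambda_3}W^0|_2\lesssim(\lambda_3^{1/2}\mathcal N)^{7/10}\lambda_3^{3(1-s)/10}.$$
Hence $\lambda_3\delta_\infty|Q_{\lambda_3}W^0|_2\lesssim\lambda_3^{4/7}BA_{\lambda_3}$. One of the two highest-frequency factors is always a piece of $W^0$ or is $W^\sharp$. So the extra term is bounded in the same way as the $\lambda_3^{4/7}B$ term of Lemma 4.1, and Corollary 4.2 still applies.

Three configurations remain.

**(a) The background has the lowest frequency $\mu\lesssim\lambda$.** The bound is (4.3) times $(\lambda/\mu)^{1-l}$, with $A_2A_3\sim A^2$. Here $l$ is the number of derivatives on the background factor, and $\mathbf v$ counts as one derivative.

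| $l$ | range | bound, divided by $\lambda^{0+}A^2$ |
|---|---|---|
| 0 | $\mu>\nu'$ | $\lambda^{11/7}\mu^{-7/4}+\lambda\mu^{-27/22}\lesssim\lambda^{-1/280}$ |
| 1 or 2 | $\mu>\nu$ | $\lambda^{4/7}\mu^{-3/4}+\mu^{-5/22}\lesssim\lambda^{-1/84}$ |
| 2 | $\mu\le\nu$ | $\mu^{5/4}/\lambda\le\lambda^{-1/36}$ |

**(b) Case I, with both inputs at frequency $\mu\gg\lambda$.** We have $A_\mu\lesssim A$. Estimate (4.2) gives
$$\mu^{0+}\mu^{21/22}\mu^{1-s}A^2\lesssim\mu^{0+}\mu^{-1/44}A^2.$$

**(c) Case II, with the background at a highest frequency.** Here $A^2=\lambda\mathcal N^2$, and the two inputs carry two derivatives in total. Whether the lowest frequency belongs to $W^0$ or to $W^\sharp$, estimate (4.2) gives
$$\lambda_3^{0+}\lambda_3^{3/2-s}\min\big\{\lambda_1^{8/11},\ \lambda_3^{4/7}\lambda_1^{-3/11}+\lambda_1^{5/11}\big\}A^2.$$
Use the first entry when $\lambda_1\le\lambda_3^{4/7}$ and the second otherwise. The minimum is then $O(\lambda_3^{5/11})$, so the bound is $\lambda_3^{0+}\lambda_3^{-1/44}A^2$.

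All these pieces sum to $O(\lambda^{-\epsilon}A^2)$.

*Summation.* Multiply the inequality of Proposition 6.1 by $w_\lambda^2\lambda^{2\sigma-2}$, and sum over $\lambda\ge\lambda_0$ and over the charts. The perturbative terms are summed by Cauchy–Schwarz at each time. The commutator $[P_\lambda,\zeta]$ gains a factor $\lambda^{-1}$. For $\lambda<\lambda_0$, integrate (2.4) directly in time. For any $t_1\in J$ we obtain
$$\mathcal N^2\le C\mathcal N(t_1)^2+\Big(C\lambda_0^{-\epsilon}+C(\lambda_0)\int_JB^2\,dt\Big)\mathcal N^2.$$

Fix $\lambda_0$ large. By Proposition 3.2, $I$ splits into a bounded number of intervals $J$ on which the bracket is at most $\frac12$. Iterating over these intervals proves the proposition. ∎

## 8. Proofs of the theorems

**Lemma 8.1.** Let $r\ge s>87/44$. Every datum in $\mathcal D^s_M\cap\mathcal H^r$ is the $\mathcal H^r$ limit of smooth data in $\mathcal D^s_{2M}$.

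*Proof.* We correct a smooth approximation in three steps. The first follows the linearisation stability argument of [FMM].

*Momentum constraint.* Let $\hat k$ be the traceless part of $k$. We claim that the map $(g,\hat k)\mapsto\operatorname{div}_g\hat k$, on pairs with $\hat k$ traceless, has surjective derivative into $H^{r-2}$.

Vary $\hat k$ by conformal Lie derivatives. This produces the conformal vector Laplacian, whose cokernel consists of the conformal Killing fields $K\in H^r$, with $\mathcal L_Kg=fg$.

Suppose such a $K$ annihilates all variations. Let $\pi^{ij}=\hat k^{ij}\sqrt{\det g}$. Vary $\int\pi\cdot\mathcal L_Kg$ with $\dot g$ arbitrary and $\dot\pi=-\frac13(\pi\cdot\dot g)g^{-1}$. This gives $\mathcal L_K\pi=-f\pi$, and hence $K|\hat k|^2=-3f|\hat k|^2$.

We also have $KR=-fR-2\Delta f$. These identities hold in $H^{r-3}$, because $r>3/2$. Applying $K$ to $R=|\hat k|^2-\frac23t_0^2$ now gives $(-\Delta+|k|^2)f=0$, so $f=0$. The linearisation of $U$ in the direction $\mathcal L_Kg$ is $\mathcal J_gK$. Thus $\mathcal J_gK=0$ and $K=0$, which proves the claim.

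The derivative is therefore already surjective on conformal Lie derivatives plus a finite-dimensional space of smooth variations. By the implicit function theorem, any nearby smooth pair can be corrected within this family to a nearby TT pair. The correction is smooth by elliptic regularity.

*Hamiltonian constraint.* At the given datum, the Lichnerowicz equation has linearisation $8(-\Delta+|k|^2)$, which is invertible. The implicit function theorem gives smooth conformal factors tending to 1 in $H^r$.

*Gauge.* Since $\mathcal J_g$ is invertible, the corrected metrics admit smooth harmonic diffeomorphisms to $(\Sigma,\hat g)$ tending to the identity in $H^{r+1}$. Push the data forward. They still converge in $\mathcal H^r$, because $H^{r+1}$ diffeomorphisms form a topological group acting continuously on $\mathcal H^r$ [IKT]. ∎

### Proof of Theorem 1

Fix $87/44<s_0<\min(s,2)$. We apply §§2–7 with $s_0$ in place of $s$.

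*Smooth data.* Smooth data in $\mathcal D^s_{2M}$ have a smooth local solution. Indeed, take their Choquet-Bruhat development. Invertibility of the lapse operator gives a local CMC foliation, and invertibility of $\mathcal J_g$ gives harmonic coordinates on its leaves.

As long as this solution is controlled in $\mathcal H^{s_0}$ with constant $4M$, Proposition 7.1 bounds it in every $\mathcal H^r$. In particular it is bounded in $\mathcal H^s$ by $C(M)$.

The solution is also Lipschitz in time with values in $\mathcal H^{s_0-1}$. By interpolation, it stays within $C|t-t_0|^\epsilon$ of its datum in $\mathcal H^{s_0}$. The conditions (1.4) are stable under such perturbations, so they hold with constant $3M$ for $|t-t_0|\le T(M)$. By continuity and the bounds in all $\mathcal H^r$, the smooth solution exists on all of $I$.

*Rough data.* Let a sequence of smooth data converge in $\mathcal H^s$. Choose a weight $w_\lambda\to\infty$ as in §2.2 for which the sequence is bounded in the weighted $\mathcal H^s$ norm.

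By Case I, the solutions have uniformly small high-frequency tails in $C(I;\mathcal H^s)$. By Case II, they are Cauchy in $C(I;\mathcal H^{1/2})$. Hence they converge in $C(I;\mathcal H^s)$, and the limit solves (1.1)–(1.3).

By Lemma 8.1, the solution map therefore extends continuously to $\mathcal D^s_M$. The same argument in $\mathcal H^r$ proves (2). The time regularity follows from (1.1), the $L^2C^{-1/4}$ bound from Proposition 3.2, and the Lipschitz bound from Case II.

*Uniqueness.* Suppose another solution in $C(I;\mathcal H^s)$ agrees with ours at some time. It is then controlled near that time, so by Case II the two agree nearby. The set of times at which they agree is thus open and closed. ∎

### Proof of Theorem 2

We modify the gauge in finitely many modes. Let $\pi$ be the spectral projector of $1-\hat\Delta$, acting on vector fields, onto eigenvalues at most $K^2$. Let $\mathcal Z$ be its range. We impose
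$$U\in\mathcal Z,\qquad\pi Y=0,$$
with $K$ large in terms of $M$. On $\ker\pi$ we have $\|X\|_{H^{\sigma-\epsilon}}\le K^{-\epsilon}\|X\|_{H^\sigma}$.

*The initial gauge.* We seek a diffeomorphism $\Phi=\exp_{\hat g}X$ with $X\in\ker\pi$ and $U(\Phi_*g)=z\in\mathcal Z$. This says that the tension field of $\Phi$ is $-z\circ\Phi$. After parallel transport, the equation reads
$$g^{ab}\hat\nabla_a\hat\nabla_bX+z=U(g)+\mathcal E(X,z),\qquad\mathcal E(0,z)=0.$$
By Gårding's inequality, the left side is an isomorphism from $(\ker\pi\cap H^{s+1})\times\mathcal Z$ onto $H^{s-1}$, uniformly for large $K$. Here $\mathcal Z$ carries the $H^{s-1}$ norm.

On bounded sets, $\mathcal E$ has Lipschitz constant $O(K^{-\epsilon})$. The terms coming from the tension field each contain a norm of $X$ lower than $H^{s+1}$. The term $z\circ\Phi-z$ and its differences are estimated in $H^1$, using
$$\|z\|_{H^2}\|X\|_\infty+\|z\|_{H^1}\|\partial X\|_\infty\lesssim K^{7/2-2s}\|z\|_{H^{s-1}}\|X\|_{H^{s+1}}.$$
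The contraction principle gives $\Phi$, close to the identity in $C^1$ and smooth by elliptic regularity. The transformed data obey the first three bounds of (1.4), with a constant independent of $K$.

*The evolution.* The shift equation becomes the projection under $1-\pi$ of the second equation in (1.3), with $\mathcal J_gY+[Y,U]$ on the left. Since $\hat\nabla g$ and $U$ are bounded in $L^5$,
$$-\langle\mathcal J_gY+[Y,U],Y\rangle\ge c\|Y\|_{H^1}^2-C\|Y\|_{L^2}^2,$$
with $c$ and $C$ independent of $K$. Fix $K$ so large that this form is coercive on $\ker\pi$. This coercivity replaces the last condition in (1.4).

The gauge exists locally in time. By the implicit function theorem, the condition $U\in\mathcal Z$ leaves a finite-dimensional family of coordinates on each CMC leaf. The condition $\pi Y=0$ is an ordinary differential equation on that family.

Since $\mathcal Z$ is finite-dimensional, $U$ and $\partial_tU$ are bounded in every $C^j$. The new terms in (2.1), (2.4) and (2.6) are elements of $\mathcal Z$ or have the form $F\cdot(V,\partial\mathfrak e,1)$, with $F$ now depending also on $U(t)$. These are lower-order terms that satisfy the bounds already used. So §§2–7 hold in Case I, and the continuity argument for smooth data in Theorem 1 completes the proof. ∎
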